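# Every transitive Anosov flow can be made volume preserving

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every topologically transitive Anosov flow is orbit equivalent to a smooth volume-preserving Anosov flow, with no restriction on dimension or codimension. Asaoka proved this in codimension one and conjectured it in general. The new vector field lives on the same smooth manifold, is arbitrarily $C^0$-close to the given one, and is joined to it by a straight segment of Anosov vector fields. The analogous result for Anosov diffeomorphisms follows.

## 1. Introduction

Throughout, $M$ is a closed connected $C^\infty$ manifold, and a *volume* is a positive $C^\infty$ density.

**Previous results.** Asaoka [1], extending a method of Cawley [4], proved that a transitive *codimension-one* Anosov flow is orbit equivalent to a smooth volume-preserving one. He conjectured that the hypothesis on the codimension is unnecessary.

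In dimension three, Shannon [13] constructed smooth models of transitive topological Anosov flows. Also in dimension three, Gu and Shi [9] realized all normalized Hölder stable and unstable Jacobians. They further showed that transitive flows related by an orbit equivalence homotopic to the identity are joined by a path of Anosov flows.

Anosov diffeomorphisms of infranilmanifolds have affine models by the Franks–Manning theorem. For flows there is no such classification, even in codimension one: Fenley, Mann and Potrie [7] disproved the Verjovsky conjecture. I know of no general result on Asaoka's conjecture when both strong bundles have dimension at least two.

We prove the conjecture in a stronger form.

**Theorem.** *Let $X$ be a $C^\infty$ vector field generating a topologically transitive Anosov flow on $M$. There is a $C^\infty$ vector field $Y$, arbitrarily $C^0$-close to $X$, such that*

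1. *$Y$ preserves a volume;*
2. *$(1-\alpha)X+\alpha Y$ is Anosov for every $\alpha\in[0,1]$.*

*In particular, $X$ and $Y$ are orbit equivalent by a homeomorphism homotopic to the identity.*

The last sentence follows from structural stability. Volume-preserving Anosov flows are transitive, so an Anosov flow has a volume-preserving model if and only if it is transitive.

**Corollary.** *Every transitive $C^\infty$ Anosov diffeomorphism is isotopic through Anosov diffeomorphisms, and hence conjugate, to a $C^\infty$ volume-preserving one.*

*Proof.* Apply the theorem to the suspension. All the fields $(1-\alpha)X+\alpha Y$ are transverse to the fibres, and their return maps give the isotopy. ∎

**Method.** We smooth an $X$-invariant measure with Gaussian kernels. The result is a volume preserved by an explicit vector field. Its hyperbolicity is governed by the covariance of the measure inside a kernel. We need two ingredients: a metric that makes the possible loss of hyperbolicity small, and an equilibrium state whose covariance is nondegenerate for a definite fraction of the time on *every* orbit.

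Prescribing Jacobians by equilibrium states goes back to [4, 1]. The covariance identity in §4 is classical in statistics, and transport along Gaussian smoothing appears in Kim–Milman [11]. In §5 we use Shilnikov's cross coordinates. The markers of §6 are a quantitative form of Krieger's [12], built with the ruling-set idea of [2].

## 2. Conventions and standard facts

Let $f^t$ be the flow of $X$, with strong bundles $E^s,E^u$ and strong leaves $W^s,W^u$. Put $n=\dim E^u$. Fix a smooth adapted metric $g_0$, so that
$$2\lambda_0g_0\le L_Xg_0\le2\Lambda_0g_0\ \text{ on }E^u,\qquad 2\lambda_0g_0\le -L_Xg_0\le2\Lambda_0g_0\ \text{ on }E^s .$$
Fix $0<\lambda<\lambda_0$ and $\Lambda>\Lambda_0$. A smooth metric $g$ is *admissible* if:

- it satisfies these inequalities with $\lambda,\Lambda$ in place of $\lambda_0,\Lambda_0$;
- $|L_Xg|\le 2\Lambda g$ on $TM$;
- $|X|$ is within $1/100$ of $1$, and the splitting is orthogonal up to angle $1/100$.

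Distances refer to $g$, and $B(x,a)$ is the ball of radius $a$ in $W^u(x)$.

Using $g_0$, let $m$ be the volume on unstable leaves, and put
$$\phi^u=\partial_t|_0\log\det Df^t|_{E^u},\qquad \phi^s=-\partial_t|_0\log\det Df^t|_{E^s},\qquad J_t=\exp\int_0^t\phi^u\circ f^s\,ds .$$
The functions $\phi^u,\phi^s$ are positive and Hölder. For a family $\mathfrak m$ of measures on unstable leaves, set $(f^{t*}\mathfrak m)(B)=\mathfrak m(f^tB)$. Let $\mathfrak m^{cu}=\int\mathfrak m\,dt$ be the induced family on weak unstable leaves.

**Constants.** The constants $C,c$, and those implicit in $\asymp$, do **not** depend on the admissible metric $g$ or on the scale $r$ introduced below. Constants in $O(\cdot)$ may depend on $g$.

We use the following facts; see [8] for general background.

**(F1)** The flow is expansive. There is $\epsilon_0=\epsilon_0(g)>0$ with the following property. If $d(f^tx,f^ty)\le\epsilon\le\epsilon_0$ for $t\in[a,b]$, there are a point $z$ and $|\theta|\le C\epsilon$ with $f^az\in W^s_{C\epsilon}(f^ax)$ and $f^bz\in W^u_{C\epsilon}(f^{b+\theta}y)$. Hence
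$$d(f^tx,f^{t+\theta}y)\le 2C\epsilon\, e^{-\lambda\min(t-a,\,b-t)} .$$
The constant $C$ is absolute because the splitting is nearly orthogonal.

**(F2)** By transitivity and shadowing, there is $\tau_0$ such that the following hold for both $X$ and $-X$.

* Let $B_0(x)$ be the unit $g_0$-ball in $W^u(x)$, and let $Q(x)=\bigcup_{0\le\tau\le\tau_0}f^\tau B_0(x)$. Any $Q(x)$ is covered by boundedly many pieces, each sent into any given $Q(x')$ by a strong stable holonomy of bounded $g_0$-length.
* Any sequence of orbit segments is shadowed by one orbit, with transition times in $[1,\tau_0-1]$. The error is $O(e^{-\lambda t})$ at time-distance $t$ from the ends of a segment.

**(F3)** (Bowen [3]) The flow is a time-preserving, bounded-to-one Hölder factor of a suspension of a subshift of finite type with Hölder roof.

**(F4)** (Haydn [10]; see also [5, §3]) Let $V$ be Hölder, with pressure $\beta$ and equilibrium state $\nu$. There is a continuous family $\mu^u$ of fully supported Radon measures on unstable leaves such that
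$$\mu^u=e^{\int_0^t(V\circ f^s-\beta)\,ds}\,f^{t*}\mu^u .$$
A strong stable holonomy $y\mapsto y'$ has Jacobian $\exp\int_0^\infty(V(f^ty')-V(f^ty))\,dt$ for $\mu^{cu}$. Put
$$\nu^u_x=G_x\,\mu^u,\qquad G_x(y)=\exp\int_{-\infty}^0(V(f^ty)-V(f^tx))\,dt ,$$
and define $\nu^s_x$ by reversing time. Up to constant factors, these measures depend only on the leaf and are preserved by the flow. In local product coordinates at $x$, the measure $\nu$ has a positive density with respect to $\nu^s_x\otimes dt\otimes\nu^u_x$. The logarithm of this density is continuous, uniformly in $x$.

**(F5)** (Doering [6]) A nonsingular field $Y$ is Anosov if the induced linear flow on $TM/\mathbb RY$ is uniformly hyperbolic.

## 3. The two ingredients

For an admissible $g$, define the symmetric operator $A$ and the form $q$ on $E^u$ by
$$L_Xg=2g(A\,\cdot,\cdot),\qquad q=g(A^{-1}\cdot,\cdot).$$
Thus $\lambda\le A\le\Lambda$.

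**Lemma 1.** *For every $\delta>0$ there is an admissible $g$ such that $L_Xq\ge(2-\delta)g$ on $E^u$, and the same holds for $-X$ on $E^s$.*

*Proof.* Identify the fibres of $E^u$ along an orbit by $Df^t$. Then $g_0$ becomes a curve $G_0(t)$ of positive matrices. Set
$$M_j(t)=\int_{\mathbb R}(s-t)^je^{-\epsilon(s-t)^2/2}\,G_0(s)^{-1}ds,\qquad \Sigma=M_0,\qquad G=\Sigma^{-1}.$$
This defines a continuous metric on $E^u$ with continuous derivatives along the flow. The bounds $2\lambda_0G_0\le\dot G_0\le2\Lambda_0G_0$ are linear conditions on $G_0^{-1}$, so they pass to $G$.

We have $\dot\Sigma=\epsilon M_1$ and $\ddot\Sigma=\epsilon^2M_2-\epsilon\Sigma$. Positivity of the block matrix $(M_{i+j})_{i,j=0,1}$ gives $M_2\ge M_1\Sigma^{-1}M_1$. Since $A=-\frac12\dot\Sigma\Sigma^{-1}$,
$$G\dot A=-\tfrac12G(\ddot\Sigma-\dot\Sigma\Sigma^{-1}\dot\Sigma)G\le\tfrac\epsilon2G .$$
Therefore
$$\dot q=2G-(A^{-1})^{\mathsf T}G\dot AA^{-1}\ge\Big(2-\frac{\epsilon}{2\lambda_0^2}\Big)G .$$

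Take $\epsilon$ small and do the same on $E^s$. Declare the splitting orthogonal and $|X|=1$. Finally, approximate this metric and its first two $X$-derivatives uniformly by a smooth metric. To do so, average a sufficiently close smooth $C^0$-approximation along the flow against a fixed narrow bump function. All required conditions hold with room to spare, so they persist. ∎

For a large integer $L$, put
$$r=e^{-L},\qquad \rho=r^{9/10}.$$
A measure $\sigma$ on $B(x,2\rho)$ is *$K$-spread at $x$* if
$$\sigma(B(y,\epsilon r))\le K\epsilon^n\big(1+d(x,y)/r\big)^K\,\sigma(B(x,25r))\qquad\text{for } y\in B(x,\rho),\ r\le\epsilon\le1 .$$
This property is preserved by sums and integrals of measures. Up to a change of $K$, it is also preserved by $\asymp$.

**Proposition 2.** *There is $K$, independent of $g$, with the following property. For every admissible $g$ and all large $L$, some equilibrium state $\nu$ of a Hölder potential satisfies (i) and (ii), for both $X$ and $-X$.*

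*(i) For all $x$, $\ \nu^u_x(B(x,\rho))\le e^{L^{12}}\nu^u_x(B(x,r))$.*

*(ii) Let $x_*\in M$. In every interval of length $L^{10}$, a proportion at least $1/100$ of the times $t$ have this property: if $d(f^sx,f^{s+t}x_*)\le\sqrt r$ for all $s\le0$, then $\nu^u_x$ is $K$-spread at $x$.*

We prove this in §§6–8. First we deduce the theorem.

## 4. Smoothing along unstable leaves

Define a covariant derivative on $E^u$ along orbits by $\mathcal D_t(Df^tv)=A\,Df^tv$. It preserves $g$. For nearby points $y,x$, let $\xi^u(y,x)$ be the orthogonal projection of $\exp_y^{-1}x$ to $E^u_y$. Put
$$\eta^u(y,x)=\mathcal D_t|_{t=0}\,\xi^u(f^ty,f^tx).$$
Both maps are smooth in $x$, with all $x$-derivatives continuous in $y$.

Fix a smooth even bump function $\chi$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Let $\gamma(\xi)=e^{-|\xi|^2/2r^2}\chi(|\xi|/\rho)$. For $y\in W^u_{\rm loc}(x)$, with $d_x$ taken along the leaf, define
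$$k(y,x)=\gamma(\xi^u)\,|\det d_x\xi^u|,\qquad Z(y,x)=-(d_x\xi^u)^{-1}\eta^u,$$
$$Z^u(x)=\frac{\int Z(y,x)\,k(y,x)\,d\nu^u_x(y)}{\int k(y,x)\,d\nu^u_x(y)} .$$
The field $Z^u$ is tangent to $E^u$ and has size $O(\rho)$. It is continuous on $M$, and so is its leafwise derivative.

Use leafwise normal coordinates centred at $x$. Let $\Gamma(x)\ge0$ be the covariance matrix of $y/r$ for the probability measure proportional to $k(y,x)\,d\nu^u_x(y)$.

**Lemma 3.** *Along the leaves, $\nabla Z^u=A(\Gamma-I)+O(r^{7/10})$. If $\nu_x^u$ is $K$-spread at $x$, then $\Gamma(x)\ge c_0I$, where $c_0=c_0(K,n)\in(0,1]$.*

*Proof.* In these coordinates, for $|y|\le\rho$,
$$Z=Ay+O(\rho^2),\qquad d_xZ=-A+O(\rho),$$
$$d_xk=\big(r^{-2}\langle y,\cdot\rangle+O(\rho^2/r^2)\big)k+O\big(\rho^{-1}e^{-\rho^2/32r^2}\big).$$
The last term comes from the cutoff. By Proposition 2(i) and $\rho^2/r^2=e^{L/5}$, its contribution is smaller than any power of $r$. Differentiating the quotient gives $-A+A\Gamma+O(\rho^3/r^2)$.

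Next, $k\le2e^{-|y|^2/4r^2}$ everywhere, and $k\ge e^{-400}$ on $B(x,25r)$. Cover a slab of width $\epsilon r$ by balls of radius $\epsilon r$, at most $C(j/\epsilon)^{n-1}$ of them centred in $B(x,jr)$. If $\nu^u_x$ is $K$-spread, the slab has probability at most $C(K,n)\epsilon$. Choosing $\epsilon$ so that this is at most $1/2$ bounds every directional variance from below. ∎

**Choice of parameters.** Put $\delta=c_0\lambda/(200\Lambda)$. Take $g$ from Lemma 1, and then take $L$ large. This order is legitimate because $K$ does not depend on $g$.

**Lemma 4.** *Let $\alpha\in[0,1]$. Suppose that $\dot x=(X+\alpha Z^u)(x)$, and that $v(t)\in E^u_{x(t)}$ solves $\nabla_tv=\nabla_v(X+\alpha Z^u)$. Then $|v(L^{10})|\ge4|v(0)|$.*

*Proof.* The curve $f^{-t}x(t)$ is tangent to $E^u$, so it lies in one unstable leaf. The form $q$ is uniformly smooth along weak unstable leaves. By Lemma 3,
$$(L_{Z^u}q)(v,v)=2\langle(\Gamma-I)v,v\rangle+O(r^{7/10})|v|^2 .$$
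Together with Lemma 1, this gives
$$\frac d{dt}q(v,v)\ge2\big\langle((1-\alpha)I+\alpha\Gamma)v,v\big\rangle-2\delta|v|^2. \tag{1}$$

Let $x_*=f^{-L^{10}}x(L^{10})$. For $s\le0$ and $t\le t'\le L^{10}$, the curve $t'\mapsto f^{s+t-t'}x(t')$ has speed $O(\rho e^{-\lambda(t'-t)})$. Hence $d(f^sx(t),f^{s+t}x_*)=O(\rho)\le\sqrt r$.

By Proposition 2(ii) and Lemma 3, we have $\Gamma(x(t))\ge c_0I$ for at least $1/100$ of the times. Since $\lambda q\le g\le\Lambda q$, inequality (1) shows that $\log q(v,v)$ increases by at least
$$(2c_0\lambda/100-2\delta\Lambda)L^{10}=c_0\lambda L^{10}/100 .$$
This suffices for large $L$. ∎

Define $\xi^s,\eta^s,Z^s$ by the same formulas on stable leaves. The field $-Z^s$ is the one obtained by applying the above construction to $-X$. So $X+\alpha Z^s$ contracts $E^s$ by a factor of at least $4$ in time $L^{10}$.

## 5. Proof of the theorem

Now $g,r,\nu$ are fixed, and an integer $T$ tends to infinity. In this section implicit constants may depend on $r$. All estimates are uniform in the base point, and $O_*$ denotes a quantity exponentially small in $T$.

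For $v=v^s+v^0X+v^u$, put
$$\|v\|_T=|Df^{-T}v^s|+|v^0|+|Df^Tv^u| .$$

### The invariant volume

For nearby $y,x$, define the smooth function $\theta(y,x)$ by $f^{-\theta}x\in\exp_y(X^\perp)$. Then $\theta(y,f^\tau x)=\theta(y,x)+\tau$. Moreover, $\dot\theta=\partial_t|_0\theta(f^ty,f^tx)$ vanishes when $x$ is on the local orbit of $y$.

On the Bowen ball $\{x:\max_{|t|\le T}d(f^tx,f^ty)<\epsilon_0\}$, define
$$\zeta_y(x)=\big(\xi^s(f^{-T}y,f^{-T}x),\ \theta(y,x),\ \xi^u(f^Ty,f^Tx)\big).$$
Define $\dot\zeta_y$ in the same way from $(\eta^s,\dot\theta,\eta^u)$.

We may assume that $\epsilon_0(g)$ is small. By (F1) and near-orthogonality, $|\zeta_y(x)|$ is comparable to the Bowen distance, and $|d\zeta_yv|$ is comparable to $\|v\|_T$. So $d\zeta_y$ is invertible, and
$$\omega_y=\zeta_y^*\big(\gamma(a)\,\chi(T\tau)\,\gamma(b)\,|da\,d\tau\,db|\big)$$
extends by zero to a smooth nonnegative density on $M$. Put
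$$Z_y=-(d\zeta_y)^{-1}\dot\zeta_y,\qquad \omega=\int\omega_y\,d\nu(y),\qquad Y=X+\frac1\omega\int Z_y\,\omega_y\,d\nu(y).$$
Since $\nu$ has full support, $\omega$ is a volume and $Y$ is smooth.

If $\dot x=X+Z_{f^ty}$, then $\zeta_{f^ty}(x(t))$ is parallel. Parallel transport is isometric and $\gamma$ is radial, so
$$\partial_t|_0\,\omega_{f^ty}+\operatorname{div}\big((X+Z_y)\,\omega_y\big)=0 .$$
Integrating against the invariant measure $\nu$ gives $\operatorname{div}(Y\omega)=0$. **Thus $Y$ preserves $\omega$.**

### The 1-jet of $Y$

Fix $x$ and put $x_\pm=f^{\pm T}x$. Let $\iota^u$ be the inverse of $\xi^u(x_+,\cdot)$ on $W^u_{\rm loc}(x_+)$, and define $\iota^s$ similarly at $x_-$. Consider the chart
$$\Phi(a,\tau,b)=f^\tau\zeta_x^{-1}(a,0,b).$$
We claim that, up to errors $O_*$ in the 2-jets at the origin,
$$f^{-T}\Phi=f^\tau\iota^s(a),\qquad \Phi=f^\tau x,\qquad f^T\Phi=f^\tau\iota^u(b). \tag{2}$$

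Indeed, the points $x_j=f^j\Phi(a,0,b)$, $|j|\le T$, solve $x_{j+1}=f^1(x_j)$ with three boundary conditions prescribing $\zeta_x$. Write this system in exponential charts at the points $f^jx$, with the supremum norm. It has uniformly bounded derivatives of every order. Its linearization has an inverse of norm $O(T)$: solve the stable part forwards, the unstable part backwards, and the neutral part from $j=0$, and then correct the boundary values by a homogeneous solution.

The inverse function theorem therefore gives a solution on a ball of radius $T^{-3}$, with $C^3$ norm polynomial in $T$. By (F1), the identities (2) hold on this ball with $C^0$ error $O_*$. Interpolation between $C^0$ and $C^3$ proves the claim.

The points $y$ contributing to $Y$ near $x$ lie in a product box with coordinates
$$y_-\in W^s_\rho(x_-),\qquad |\theta|\le1/T,\qquad y_+\in W^u_\rho(x_+).$$
Here $f^\theta y$ is the local product of $f^Ty_-$ and $f^{-T}y_+$. We have $\theta(y,x)=\theta+O_*$ and $d(f^{\pm T}y,y_\pm)=O(1/T)$. The box shrinks to $x$ as $T\to\infty$. So by (F4), the measure $\nu$ on it is a constant multiple of
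$$(1+o(1))\;\nu^s_{x_-}\otimes d\theta\otimes\nu^u_{x_+}. \tag{3}$$

Substitute (2) into the definitions. The first component of $\zeta_y\circ\Phi$ then depends only on $(a,\tau)$, the second is $\tau+\theta$, and the third depends only on $(\tau,b)$. The same holds for $\dot\zeta_y\circ\Phi$, except that its second component is zero. Hence, up to $O_*$ in 1-jets,
$$\omega_y=\chi(T(\tau+\theta))\,k^s_y(a,\tau)\,k^u_y(\tau,b),\qquad Z_y=\big(Z^s_y(a,\tau),\,0,\,Z^u_y(\tau,b)\big),$$
where $k_y^{s,u}$ and $Z_y^{s,u}$ have bounded 1-jets. At $\tau=0$ they differ by $o(1)$, in $C^1$, from the leafwise kernels and fields of §4 based at $y_\pm$.

Integrate using (3), normalized to mass one. The denominator in the formula for $Y$ is then bounded below. We obtain the following at the origin of the chart.

* The 1-jet of the $\tau$-component of $Y-X$ is $O_*$.
* The derivative $\partial_\tau(Y-X)$ is $O(T)$.
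* The value and the $(a,b)$-derivatives of $Y-X$ differ by $o(1)$ from those of $(Z^s(a),0,Z^u(b))$.

By the middle identity of (2), it follows that $\|Y-X\|_{C^0}=O_*$.

### Hyperbolicity

Let $x(t)$, $0\le t\le L^{10}$, be an orbit of $Y_\alpha=X+\alpha(Y-X)$. Let $v(t)$ solve its variational equation, with $v^0(0)=0$ and $\|v(0)\|_T\le1$. Put $x_\pm=f^{\pm T}x$ and $v_\pm=Df^{\pm T}v$. The three statements above and (2) give
$$\dot x_+=(X+\alpha Z^u)(x_+)+o(1),$$
$$\nabla_tv_+=\nabla_{v_+}X+\alpha\nabla_{v_+^u}Z^u+o(1)\|v\|_T+O(T)|v^0|,$$
$$\nabla_tv=\nabla_vX+O_*\|v\|_T .$$
The analogous equations hold for $x_-,v_-$ with $Z^s$.

Initially $|v|=O_*$. Gronwall's inequality, applied to $|v_-|+|v_+|+T^2|v|$, shows that this quantity stays bounded. Thus $T|v^0|\to0$, and $v_+-v_+^u$ and $v_--v_-^s$ tend to zero. By Arzelà–Ascoli, along any sequence $T\to\infty$ the pairs $(x_\pm,v_\pm)$ subconverge to solutions of the two *uncoupled* leafwise systems of §4.

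Identify $TM/\mathbb RY_\alpha$ with $E^s\oplus E^u$. Projection along $Y_\alpha$ changes $v$ by $o(1)$ in $\|\cdot\|_T$, because $\|Y_\alpha\|_T$ is bounded. Now apply Lemma 4 and uniqueness for linear differential equations. For large $T$, uniformly in $x$ and $\alpha$, the time-$L^{10}$ map on $(E^s\oplus E^u,\|\cdot\|_T)$ has the following form:

- its stable block has norm at most $1/3$;
- its unstable block expands by at least $3$;
- its off-diagonal blocks have norm at most $1/100$.

The cone criterion and (F5) show that $Y_\alpha$ is Anosov. This proves the theorem, given Proposition 2. ∎

## 6. Markers

It remains to prove Proposition 2. Fix any admissible $g$, take $L$ large, and put
$$N=20(1+1/\lambda)L,\qquad \ell=L^8 .$$
The measure will resemble volume along unstable leaves during some time windows, and along stable leaves during others. Markers determine where these windows may be placed.

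Use the coding (F3) and order its alphabet. For a sequence $(a_i)$, put $S_0=\mathbb Z$ and
$$S_j=\{i\in S_{j-1}:\ a_{i+j}\le a_{i'+j}\text{ for all }i'\in S_{j-1}\text{ with }|i-i'|\le L^2\}.$$
Following strictly decreasing symbols shows that every point of $S_{j-1}$ is within $O(L^2)$ of $S_j$. So $S=S_{L^4}$ has gaps $O(L^6)$. Membership of $i$ in $S$ depends only on symbols within $O(L^6)$ of $i$.

Call $i\in S$ a *beacon* if no other point of $S$ is within $L^2$ of it. If $i<i'\le i+L^2$ both lie in $S$, then $a_{i+j}=a_{i'+j}$ for $1\le j\le L^4$.

Let $\mathcal M\subset M$ be the image of the set of base points of the suspension at which $0$ is a beacon. Let $\mathcal P$ be the union of the periodic orbits of period at most $L^2$ times the maximum of the roof. Define
$$\Delta(y)=\min_{p\in\mathcal P}\ \max_{-L^3\le t\le0}d(f^ty,f^tp),$$
$$p_1(y)=\inf_{z\in\mathcal M}\ \max_{|t|\le L^7}d(f^{t-2L^7}y,f^tz),\qquad p_2(y)=\operatorname{dist}\big(\Delta(y),[r,2r]\big).$$
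Note that $\Delta(f^ty)\le e^{\Lambda|t|}\Delta(y)$.

Call $s$ a *candidate* on the orbit of $x_*$ if some $y$ satisfies
$$\min(p_1,p_2)(f^sy)\le r/2\quad\text{and}\quad d(f^ty,f^tx_*)\le2\sqrt r\ \text{ for all }t\le s+N .$$

**Lemma 5.**

*(a) Every orbit segment of length $4L^7$ contains a point with $p_1=0$ or $\Delta<r$.*

*(b) If $0\le t\le t_1\le L^3/2$ and $\Delta(y),\Delta(f^{t_1}y)\le\epsilon\le r^{1/4}$, then $\Delta(f^ty)\le C\epsilon e^{-\lambda\min(t,\,t_1-t)}$.*

*(c) Every closed ball $\overline B(x,20r)$ contains a point with $\Delta\ge3r$.*

*(d) The candidates in any interval of length $L^2$ are covered by $O(1)$ intervals of length $N$.*

*Proof.* (a) Code the orbit, and take a point of $S$ about $L^7$ time units after the start. If it is a beacon, then $p_1$ vanishes $2L^7$ units later. Otherwise a nearby word of length $L^4$ has period at most $L^2$. In the middle of that word the orbit is $O(e^{-cL^4})$-close to $\mathcal P$, so $\Delta<r$ there.

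For (b) and (c) we need a separation property:

> Two points of $\mathcal P$ that stay $2r^{1/4}$-close for time $L^3/2$ lie on the same local orbit.

By (F1), after flowing and making a small time shift, we may assume that the two points $p,p'$ are $O(e^{-\lambda L^3/4})$-close. Their periods $t_p,t_{p'}$ are $O(L^2)$. The points $p$ and $f^{t_{p'}}p$ are therefore $O(e^{-cL^3})$-close throughout their common period $t_p$, and hence for all time. By expansivity, $p$ has a period equal to $t_{p'}+O(e^{-cL^3})$. So $p$ and $p'$ stay close for all time after a linear reparametrization. Expansivity now proves the property.

(b) By separation, the periodic points realizing $\Delta(y)$ and $\Delta(f^{t_1}y)$ give the same orbit, up to a time shift of size at most $C\epsilon$. So $y$ follows a single periodic orbit within $C\epsilon$ on $[-L^3,t_1]$. Apply (F1).

(c) Take $y\in W^u(x)$ at leaf distance $20r$, and suppose that $\Delta(x),\Delta(y)<3r$. By separation, the realizing periodic points differ by a small time shift. Comparing at time $-L^3$, where the orbits of $x$ and $y$ are extremely close, bounds this shift by $7r$. Comparing at time $0$ then gives $d(x,y)\le14r$, a contradiction.

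(d) Suppose that $s_1\le s-N$, $s$, and $s_2\ge s+N$ are candidates in the interval, all arising from $p_2$. Let $y$ be a witness for $s$. Then $\Delta(f^{s_i}x_*)\le3\sqrt r$. Applying (b) to $x_*$ gives $\Delta(f^{s\pm N}y)\le C\sqrt r$. Applying (b) to $y$ then gives $\Delta(f^sy)<r/2$, a contradiction. So two intervals of length $N$ cover these candidates.

Now take the interval to be $[0,L^2]$. A candidate $s$ arising from $p_1$ gives a symbolic orbit with a beacon at time $s-2L^7$. Its projection $3\sqrt r$-shadows $x_*$ on $I=[L^2-3L^7,-L^7]$.

Fix a large integer $j_0$, independent of $L$. Sort these symbolic orbits into $O(1)$ classes by recording, at each end of $I$, the symbols within $j_0$ places and the height to accuracy $1/j_0$.

We claim that only $O(1)$ different words are read during $I$ within one class. Attach to all these words a common past and a common future, both extending the recorded symbols. Choose the future not eventually periodic. Distinct words then give distinct sequences. By Hölder continuity, their projected orbits are uniformly close for all time if $j_0$ is large. By expansivity, they agree up to time shifts smaller than half the minimum of the roof. They thus give distinct preimages of one point of $M$, and (F3) proves the claim.

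Each word determines the beacons near the middle of $I$, and determines their times up to $O(1)$. Beacons are more than $L^2$ symbols apart. This proves (d). ∎

## 7. The equilibrium state

### Rods

A *piece* occupies a time interval and assigns a weight in $(0,1]$ to the orbit segment over that interval. There are two kinds.

A *test* has fixed duration and weight $e^{-p/r^2}$. Its *penalty* $p\ge0$ is a 1-Lipschitz function of the segment in the supremum distance. Fix three distinct periodic orbits, a heteroclinic point $h$ from the first to the second, and a point $h'$ on the third. We use these tests.

* A *tick* $\mathsf T$ has duration $60N$. Its penalty is the distance to $(f^th)_{|t|\le30N}$.
* A *flag* $\mathsf F$ has duration $30N$. Its penalty is the distance to $(f^th')_{|t|\le15N}$.
* The *marker* $\mathsf M^+$ has duration $3L^7$. Its penalty is $\min(p_1,p_2)$ at the final point of the segment.
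* The marker $\mathsf M^-$ is the corresponding test for $-X$.

A *window* has duration equal to a nominal length plus a free parameter $\tau\in[0,\tau_0]$. A window $\mathsf U$ has weight $e^{-\int\phi^u}$, and a window $\mathsf S$ has weight $e^{-\int\phi^s}$. The nominal length is $10N$, except for $\mathsf U_\ell$ and $\mathsf S_\ell$, where it is $\ell$.

A *rod* $R$ is a placement, on an interval $[R^-,R^+]$, of the consecutive pieces
$$\mathsf M^+\ \mathsf U_\ell\ \mathsf F\ (\mathsf S\,\mathsf U\,\mathsf T)^{\ell}\ \mathsf S\,\mathsf U\ \mathsf F\ \mathsf S_\ell\ \mathsf M^- .$$
The pattern is symmetric under time reversal. A rod is specified by $R^-$ and its $2\ell+4$ window parameters, and $dR$ denotes Lebesgue measure in these variables. The maximal length of a rod is $D=O(L^9)$.

Let $z_y(R)$ be a constant $\kappa>0$ times the product of the weights of the pieces along the orbit of $y$. Put $\bar z=\kappa\tau_0^{2\ell+4}$. Define
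$$\Xi_y(a,b)=\sum_{j\ge0}\int z_y(R_1)\cdots z_y(R_j)\,dR_1\cdots dR_j ,$$
where the integral is over disjoint rods in $[a,b]$, listed in increasing order.

At most one rod of a configuration covers a given time, and at most one starts in a given unit interval. Hence, for $a\le b\le b'$,
$$1\le\frac{\Xi(a,b')}{\Xi(a,b)\,\Xi(b,b')}\le1+\bar zD,\qquad \Xi(a,b)\le(1+\bar z)^{b-a+1}. \tag{4}$$

Summing geometric series gives the following distortion bound.

**(D)** *The product of the weights of any disjoint family of pieces changes by a factor of at most $2$ in either of these situations: the pieces lie in $[0,\infty)$ and $y$ moves at most $r^3$ along $W^s$; or the pieces lie in $(-\infty,-N]$ and $y$ moves within a ball $B(x,2\rho)$.*

### The potential

**Lemma 6.** *There is a positive Hölder function $V$ such that*
$$\Pi_y(b):=\lim_{a\to-\infty}\frac{\Xi_y(a,b)}{\Xi_y(a,0)}=\exp\int_0^bV(f^ty)\,dt .$$
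*The limit $H(y)=\lim_{b\to\infty}\Xi_y(0,b)/\Pi_y(b)$ exists uniformly, and $(1+\bar zD)^{-1}\le H\le1$.*

*Proof.* Conditioning on the last rod gives, for $b\ge b_0\ge a+D$,
$$\Xi(a,b)=\Xi(a,b_0)+\int_{b_0<R^+\le b}\Xi(a,R^-)\,z(R)\,dR. \tag{5}$$
For $a'\le a$, put $u(b)=\Xi(a',b)/\big(\Xi(a',a)\,\Xi(a,b)\big)$. By (4), $u$ takes values in $[1,1+\bar zD]$.

By (5), $u(b)$ is an average of $u(b_0)$ and of values of $u$ on $[b_0-D,b-1]$. So all values after $b_0$ lie in the range of $u$ on $[b_0-D,b_0]$. For $b\le b_0+D$, the weight of $u(b_0)$ is bounded below by (4), uniformly in $y,a,a',b_0$. The oscillation of $u$ on $[b,\infty)$ therefore decays exponentially in $b-a$.

This gives both limits, with exponential rates, and the bounds on $H$. The limit $\Pi$ is a multiplicative cocycle satisfying (5). Its generator $V(y)$ is the integral of $\Pi_y(R^-)z_y(R)$ over the window parameters of the rods with $R^+=0$. This function is positive. It is an exponentially fast limit of functions whose Hölder norms, for a fixed exponent, grow at most exponentially in $|a|$. So it is Hölder. ∎

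In particular, $\int_a^bV(f^ty)\,dt-\log\Xi_y(a,b)$ is bounded. The same holds for the potential constructed from $-X$. The two potentials thus have the same integrals against invariant measures. **So they have the same pressure and the same equilibrium state $\nu$.** By symmetry, it suffices to prove (i) and (ii) for $X$.

We choose $\kappa$ so that the pressure equals
$$\beta=1+\max(h_{\rm top},\ \sup\phi^u,\ \sup\phi^s).$$
This is possible for the following reasons. Changing $\log\kappa$ by $a$ changes $\log\Xi(0,t)$ by at most $|a|t$, so the pressure is continuous in $\kappa$. It tends to $h_{\rm top}$ as $\kappa\to0$, because $0<V\le\bar z$.

For a lower bound, note that each test has a segment of penalty zero. For markers this follows from Lemma 5(c) and continuity of $\Delta$. Extend these segments across the nominal windows, leave a space of nominal length $10N$ between rods, and apply (F2). We get an orbit carrying infinitely many consecutive rods whose tests all have weight at least $1/2$. This remains true when the tests, and the boundaries between adjacent windows, are moved independently by at most $r^3$. Along this orbit,
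$$\Xi(0,2Dj)\ge\big(\kappa\, e^{-O(LD)}\big)^j .$$
So the pressure is at least $(\log\kappa-O(LD))/2D$. The required $\kappa$ therefore exists, and
$$\log(1+\bar z)=O(L^{10}). \tag{6}$$

### Decomposition of the leaf measures

Classify configurations of rods by the first rod ending after time $-N$. This gives
$$\Pi_y(b)=\Pi_y(-N)+\int_{-N<R^+\le b}\Pi_y(R^-\wedge-N)\,z_y(R)\,\Xi_y(R^+,b)\,dR .$$
Divide by $\Pi_y(b)$ and let $b\to\infty$. Dominated convergence applies because $V>0$ and $\Xi_y(R^+,b)/\Pi_y(b)\le1/\Pi_y(R^+)$. We obtain
$$1=\int_{R^+>-N}\Theta_R(y)\,dR,\qquad \Theta_R(y)=\frac{\Pi_y(R^-\wedge-N)}{\Pi_y(R^+)}\,z_y(R)\,H(f^{R^+}y)\le z_y(R). \tag{7}$$

Since $H$ is continuous and positive, Lemma 6 gives
$$G_x(y)\,\Pi_y(s)/\Pi_x(s)=\lim_{a\to-\infty}\Xi_y(a,s)/\Xi_x(a,s).$$
By (D), this lies in $[\frac12,2]$ for $s\le-N$ and $y\in B(x,2\rho)$. Put $\psi=H\mu^u$. Then (F4) gives, on $B(x,2\rho)$,
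$$\Theta_R\,\nu^u_x\ \asymp\ \Pi_x(R^-\wedge-N)\,z_y(R)\,e^{-\beta R^+}f^{R^+*}\psi. \tag{8}$$

### The effect of an unstable window

Call a family $\mathfrak m=F\mu^u$, with $F$ continuous and positive, *tame* if strong stable holonomies of length at most $r^3$ have Jacobian in $[\frac14,4]$ for $\mathfrak m^{cu}$.

For $\psi$ this Jacobian is $\lim_b\Xi_{y'}(0,b)/\Xi_y(0,b)$, which lies in $[\frac12,2]$ by (D).

Given a window of the rod pattern, place the pieces that follow it so that they start at time $0$. Let $z'_y$ be the product of their weights and $t'$ their total duration. The *tail* of the window is the family $\int z'_y\,e^{-\beta t'}f^{t'*}\psi$, integrated over the parameters of these pieces. By (D), every tail is tame.

For a tame family, define
$$\mathfrak m[t]=\int_0^{\tau_0}e^{-\beta\tau}J_{t+\tau}^{-1}\,f^{(t+\tau)*}\mathfrak m\,d\tau .$$
For a function $\varphi\ge0$ on a leaf, let $\overline\varphi$ and $\underline\varphi$ be its supremum and infimum over balls of radius $r^3$.

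**Lemma 7.** *For every tame $\mathfrak m$ there is $a_{\mathfrak m}>0$ such that, on every leaf and for all $t\ge2N$,*
$$C^{-1}\int\underline\varphi\,dm\le a_{\mathfrak m}^{-1}\int\varphi\,d\mathfrak m[t]\le C\int\overline\varphi\,dm .$$
*In particular, $\mathfrak m[t]$ is $C$-spread at every point.*

*Proof.* Let $\mathfrak n=J_N^{-1}f^{N*}\mathfrak m$. The map $f^N$ shrinks the holonomies in (F2) to length less than $r^3$. By tameness and bounded distortion of $J_N$, their Jacobians for $\mathfrak n^{cu}$ are $\asymp1$. So there is $a_{\mathfrak m}$ with
$$\mathfrak m[N](B_0(x))\asymp\mathfrak n^{cu}(Q(x))\asymp a_{\mathfrak m}\qquad\text{for all }x .$$

We have $\mathfrak m[t]=J_{t-N}^{-1}f^{(t-N)*}\mathfrak m[N]$. Bounded distortion gives $\mathfrak m[t](U)\asymp a_{\mathfrak m}m(U)$ for every set $U=f^{-(t-N)}B_0(x)$. Such sets have diameter less than $r^3$, and each leaf has a cover by them with multiplicity at most $C$. Summing proves the inequalities.

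For the last assertion, note that on $B(x,2\rho)$ the measure $m$ is within a factor of $2$ of a constant multiple of the $g$-volume. That constant cancels in the definition of spread. ∎

## 8. Proof of Proposition 2

**Part (i).** By (F4), for every $t$,
$$\nu_x^u=G_x(y)\,\Pi_y(t)\,e^{-\beta t}f^{t*}(H^{-1}\psi).$$
For $2N\le t\le2N+\tau_0$, the bounds (4) and (6) give $1\le\Pi_y(t)/\Pi_y(-N)\le e^{O(L^{11})}$. Also $G_x(y)\Pi_y(-N)\asymp\Pi_x(-N)$ on $B(x,2\rho)$. Averaging over $t$, we find that $\nu^u_x$ is within a factor $e^{O(L^{11})}$ of $\Pi_x(-N)\,\psi[2N]$ on this ball. Lemma 7 gives (i).

**Part (ii).** We define good times, show that only two classes of rods matter at such times, and treat each class.

### Step 1. Good times

Say that a tick or flag *occurs* on the orbit of $x_*$ where its penalty is at most $3\sqrt r$. A *train* is an occurring flag followed by $\ell-1$ occurring ticks, with all gaps in $[20N,20N+2\tau_0]$. Call $t$ *good* if:

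* **(G1)** there is no candidate in $[t-\ell-140N,\ t-\ell+2N]$;
* **(G2)** no train ends in $[t-4\ell,\ t]$;
* **(G3)** either a tick occurs with centre in $[t-47N,\ t-42N]$, or none occurs with centre in $[t-120N,\ t-30N]$.

Consider an interval of length $L^{10}$. By Lemma 5(d), (G1) fails for a proportion $O(N/L^2)$ of its times.

The point $h'$ lies on a periodic orbit disjoint from the closure of the orbit of $h$, so an occurring flag cannot overlap an occurring tick. A flag is also too long to fit in a gap of a train. Hence two trains start either within $30N$ of each other or at least $\ell N$ apart. Their lengths agree up to $O(\ell)$. So (G2) fails for a proportion $O(1/N)$ of the times.

Finally, (G3) holds on a subset of measure at least $5N$ of any interval $[a,a+300N]$. If a tick occurs with centre in $[a,a+200N]$, use the first alternative. Otherwise the second alternative holds on $[a+120N,a+230N]$.

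So good times have proportion at least $1/60-o(1)>1/100$.

From now on, assume that $0$ is good and that $d(f^sx,f^sx_*)\le\sqrt r$ for all $s\le0$. Put $B=B(x,2\rho)$. The past of every $y\in B$ is within $2\sqrt r$ of the past of $x_*$. We show that $\nu^u_x$ is $C$-spread at $x$.

### Step 2. Only two classes of rods matter

Call a rod *viable* if all its penalties are at most $r/2$ for some $y\in B$. A nonviable rod has $z_y(R)\le\kappa e^{-1/(2r)}$ on $B$. By (6), the integral of $z_y(R)$ over all nonviable rods meeting $[-2\ell,0]$ is less than $1/2$.

A viable rod with $R^+\ge-2\ell$ has its last tick centred at a nonnegative time. Otherwise its first flag and first $\ell-1$ ticks would form a train violating (G2). In particular, no viable rod ends in $[-2\ell,-N]$. So (5) gives
$$\Pi_x(-2\ell)\le\Pi_x(-N)\le2\,\Pi_x(-2\ell). \tag{9}$$

Let $s(R)$ be the time at which $\mathsf M^+$ ends. Consider two disjoint classes of rods.

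* **Class I:** $s(R)\ge-\ell+2N$.
* **Class II:** some tick of $R$ is centred in $[-48N,-41N]$.

We claim that every viable rod with $R^+>-N$ belongs to one of them.

Suppose that it is not in Class I. Then (G1) gives $s(R)<-\ell-140N$, so its first tick is centred before $-50N$. Its last tick is centred at a nonnegative time, and consecutive centres are at most $81N$ apart. So one centre lies in $[-120N,-30N]$. That tick ends by time $0$, so it occurs on the orbit of $x_*$.

By (G3), a tick therefore occurs with centre $t_2\in[-47N,-42N]$. The rod has a tick with centre $t_1$ such that $|t_1-t_2|\le41N$. Evaluating both ticks at the negative time $(t_1+t_2)/2$ gives
$$d\big(f^{(t_1-t_2)/2}h,\ f^{(t_2-t_1)/2}h\big)\le6\sqrt r .$$
Since $h$ connects distinct periodic orbits, $\inf_{t\ge1/2}d(f^th,f^{-t}h)>0$. So $|t_1-t_2|\le1$, and the rod is in Class II. This proves the claim.

Let $\sigma_{\rm I}$ and $\sigma_{\rm II}$ be the integrals of $\Theta_R\nu^u_x$ over all rods of the respective classes, viable or not. By (7),
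$$\tfrac12\nu^u_x\le\sigma_{\rm I}+\sigma_{\rm II}\le\nu^u_x\qquad\text{on }B .$$
It suffices to show that both measures are $C$-spread.

### Step 3. Class II

The window $\mathsf U$ following the distinguished tick starts at a time $t_0\le0$. Its nominal end is $t=t_0+10N\ge2N$. Fix $R^-$ and the parameters of all earlier windows. Membership in Class II does not restrict the remaining parameters.

Integrating the right side of (8) over the remaining parameters gives $F(y)\,\mathfrak m[t]$, where $\mathfrak m$ is the tail of this window. The function $F$ is a constant times the weights of the earlier pieces times $\exp(-\int_{t_0}^0\phi^u(f^sy)\,ds)$.

All earlier tests end before $-N$. By (D) and Hölder continuity of $\phi^s,\phi^u$, the function $F$ is constant on $B$ up to a bounded factor. Lemma 7 shows that $F\,\mathfrak m[t]$ is $C$-spread. Integrating over the fixed variables shows the same for $\sigma_{\rm II}$.

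### Step 4. Class I

Put $w_i=e^{-p_i/r^2}$ and $w=\max(w_1,w_2)$. Let $\mathfrak m$ be the tail of $\mathsf U_\ell$, scaled so that $a_{\mathfrak m}=1$. Rods in Class I have $R^-\ge-2\ell$. So by (8) and (9), a constant multiple of $\sigma_{\rm I}$ is $\asymp$ to
$$\sigma=\int_{-\ell+2N}^\infty w(f^sy)\,e^{-\beta s}J_s(y)\ \mathfrak m[s+\ell]\ ds .$$

Put $E(s)=e^{-\beta s}J_s(x)$. Then $E(0)=1$ and $-\beta\le(\log E)'\le-1$. For $y\in B$, the factor $e^{-\beta s}J_s(y)$ is $\asymp E(s)$ when $s\le0$, and at most $e^{-s}$ when $s\ge0$.

Define two measures by the same integral as $\sigma$:

- $\sigma'$ uses $w$ for $s\le-N$ and $w_1$ for $-N<s\le0$;
- $\sigma''$ uses $w_2$ for $-N<s\le0$ and $w$ for $s>0$.

Then $\sigma'\le\sigma\le\sigma'+\sigma''$. The marker weights in $\sigma'$ involve only times before $-N$, so they are constant on $B$ up to a factor of $2$. By Lemma 7, $\sigma'$ is $C$-spread.

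To control $\sigma''$, we find $s_*\in[-2N,0]$ such that
$$\sigma(B(x,25r))\ge c\,E(s_*)\,m(B(x,r)), \tag{10}$$
$$w_2(f^sy)\le e^{-1/(2r)}\quad\text{for } y\in B,\ \ -N\le s\le s_*-C\log\big(2+d(x,y)/r\big). \tag{11}$$

*Case 1: $w(f^{s_1}x)=1$ for some $s_1\in[-\ell/2,-2N]$.* Then $w(f^sy)\ge1/2$ for $y\in B$ and $|s-s_1|\le r^3$. Also
$$r^3E(s_1)\ge r^3e^NE(-N)\ge E(-N).$$
Lemma 7 gives (10) with $s_*=-N$, and (11) is vacuous.

*Case 2: there is no such $s_1$.* By Lemma 5(a), $\Delta(f^sx)<r$ at some time in $[-\ell/2,-2N]$. On this interval $\Delta(f^sx)$ never lies in $[r,2r]$. So $\Delta(f^{-2N}x)<r$, and hence $\Delta(f^{-2N}y)\le1.1r$ for all $y\in B$.

By Lemma 5(c), choose $y_1\in\overline B(x,20r)$ with $\Delta(y_1)\ge3r$. Let $s_*\le0$ be the first time after $-2N$ at which $\Delta(f^sy_1)=3r$.

Every $y\in B(y_1,r)$ has $\Delta(f^{s_*}y)\ge2r$. So, during $[-2N,s_*]$, the quantity $\Delta(f^sy)$ spends time at least $\Lambda^{-1}\log(3/2)$ in $[1.2r,1.8r]$. At these times $w\circ f^s=1$ on $B(y,r^3)$, and $E(s)\ge E(s_*)$. Lemma 7 and Fubini's theorem give (10).

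For $-N\le s\le s_*$, apply Lemma 5(b) to $y_1$ on $[-2N,s_*]$, and use backward contraction of unstable leaves. This gives
$$\Delta(f^sy)\le C\big(r+d(x,y)\big)e^{-\lambda(s_*-s)}\qquad(y\in B).$$
For a suitable constant in (11), the right side is at most $r/2$ in the stated range. This proves (11).

In either case, (11), the bounds on $(\log E)'$ and Lemma 7 give, for $y\in B(x,\rho)$ and $r\le\epsilon\le1$,
$$\sigma''(B(y,\epsilon r))\le C\epsilon^n\,m(B(x,r))\Big[Ne^{\beta N}e^{-1/(2r)}+\big(2+d(x,y)/r\big)^CE(s_*)+1\Big].$$
The first term in the bracket is at most $1$, and $E(s_*)\ge1$. By (10),
$$\sigma''(B(y,\epsilon r))\le C\epsilon^n\big(1+d(x,y)/r\big)^C\sigma(B(x,25r)).$$

Thus $\sigma$, and hence $\sigma_{\rm I}$, is $C$-spread. The constants $C$ depend on neither $g$ nor $r$. This proves Proposition 2, and with it the theorem. ∎
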